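\documentclass[a4paper]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}^3}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\cusp}{{\rm cusp}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}

\begin{document}

\title[Cusped lattices without cuspidal cohomology]{
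A zero of the acyclic Reidemeister torsion and
cusped lattices without cuspidal cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the order of the zero at $t=1$ of the twisted Alexander
invariant with coefficients in
$E_n={\rm Sym}^n\otimes\overline{\rm Sym}{}^n$
for cusped hyperbolic $3$-manifolds whose holonomy satisfies a condition
on its Galois conjugates.
Then we construct infinitely many commensurability classes of
non-cocompact lattices in $\PSL(2,\C)$ which satisfy this condition.
These lattices have no cuspidal cohomology in $E_n$ for any $n\ge0$,
and none of their finite index subgroups has any for $n\ge1$.
This answers questions of Finis, Grunewald and Tirao
for lattices with cusps.
\end{abstract}

\maketitle

\section{Introduction.}

The cuspidal cohomology of a lattice $\Gamma$ in $\PSL(2,\C)$ consists of
the classes which are trivial on every cusp.
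Among the irreducible finite dimensional representations,
only $E_n={\rm Sym}^n\otimes\overline{\rm Sym}{}^n$ can carry such classes,
and $\dim H^1_\cusp(\Gamma;E_n)$ is the multiplicity of a principal series
representation in the space of cusp forms
(see \cite[Section 1]{FGT}).
For $n=1$ and $n=2$ it governs the conformal and the projective
deformations of $\HH/\Gamma$ relative to the cusps.

For the Bianchi groups this dimension grows at least linearly with $n$
\cite{FGT}.
Finis, Grunewald and Tirao asked whether there are lattices with
$H^1_\cusp(\Gamma;E_n)=0$ for all $n$ \cite[Problem C]{FGT},
and their computations produced candidates with one cusp.
They also asked whether every lattice has a finite index subgroup with
non-zero cuspidal cohomology in a given $E_n$, and whether it has one whose
cohomology grows linearly with $n$ \cite[Section 1.2]{FGT}.
For lattices with cusps, the vanishing theorems which we know concern
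one small value of $n$.
They cover $2$-bridge knots for $n=1$ \cite{Kapovich, Scannell}, and
the figure eight knot, the Whitehead link and almost all twist knots
for $n=2$ \cite{HP}.
Daly \cite{Daly} certifies the case $n=2$ for punctured torus bundles
by twisted Alexander polynomials.

This paper settles the three questions for lattices with cusps.
We construct one-cusped lattices $\Gamma$, in infinitely many
commensurability classes, such that
\[
H^1_\cusp(\Gamma;E_n)=0\ \text{ for all } n\ge0,
\qquad
H^1_\cusp(\Delta;E_n)=0\ \text{ for all } n\ge1
\]
for every finite index subgroup $\Delta$ of $\Gamma$
(Theorem \ref{thm:application}).

Our result on the zero at $t=1$ is an analogue of a theorem of Yamaguchi \cite{Yamaguchi}.
He twists a non-acyclic local system on a knot exterior by a variable $t$
to make it acyclic.
Under a regularity assumption, he shows that the zero of the torsion at
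$t=1$ is exactly the one produced by the boundary torus.
Our argument runs in the opposite direction.
We prove an estimate for the acyclic complexes with $|t|=1$, $t\ne1$,
which stays uniform as $t\to1$.
Our main theorem deduces that the zero at $t=1$ comes entirely from the
boundary, with order $n+1$ for each torus.
The vanishing of the cuspidal cohomology follows on setting $t=1$.

The estimate is proved for a Galois conjugate of $E_n$.
Galois conjugation restricts the cohomology of arithmetic groups through
purity \cite{Clozel}, and if it made one tensor factor of $E_n$ unitary
we could use the classical method of
\cite{MM, Raghunathan, MFP}.
This never happens when $\Gamma$ has a parabolic element.
We replace unitarity by the existence of an equivariant map which
contracts the thick part, and we prove an inequality which is sharp enough
to survive in the cusps.
Contracting equivariant maps are studied in \cite{GK}, and
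Bismut, Ma and Zhang \cite{BMZ} obtain acyclicity for large weights on
closed manifolds from a related non-degeneracy condition.

\medskip

Section \ref{sec:review} recalls the cuspidal cohomology and the twisted
Alexander invariant, and introduces our condition on Galois conjugates.
In Section \ref{sec:main} we state and prove the main theorem.
In Section \ref{sec:applications} we verify the condition for Dehn fillings
of a pyramid orbifold and return to the questions of \cite{FGT}.

\section{Review on the cuspidal cohomology and the twisted Alexander invariant}
\label{sec:review}

\subsection{Notation}
The following symbols are fixed throughout.
\begin{itemize}
\item
$G$ is $\PSL(2,\C)$, acting on the hyperbolic space $\HH$.
\item
$V_n$ is the $n$-th symmetric power of the standard representation of
$\SL(2,\C)$, and $E_n=V_n\otimes\overline V_n$.
This is an irreducible self-dual representation of the real Lie group $G$.
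\item
$R$ is $\C[t,t^{-1}]$, and $\OO$ is its localization at the ideal $(t-1)$.
\item
For a representation $\rho$ and a field automorphism $\sigma\in\Aut(\C)$,
we obtain $\rho^\sigma$ by applying $\sigma$ to the matrix entries.
The complex conjugate of $\rho$ is $\bar\rho$.
\item
$|A|_1$ is the sum of the singular values of a linear map $A$ between
Euclidean spaces.
\end{itemize}

\subsection{Cuspidal cohomology}
\label{sub:cusp}
Let $\Delta$ be a non-cocompact lattice in $G$.
The space $H^1_\cusp(\Delta;E_n)$ is the kernel of the restriction from
$H^1(\Delta;E_n)$ to the stabilizers of the cusps.
Restriction to a finite index subgroup is injective on $H^1$ and preserves
cuspidal classes.

Suppose that $\Delta$ is torsion free.
Then $M^\circ=\HH/\Delta$ is the interior of a compact manifold $M$
bounded by tori $T_1,\ldots,T_k$, and
\[
H^1_\cusp(\Delta;E_n)=\ker\bigl(H^1(M;E_n)\to H^1(\partial M;E_n)\bigr).
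\]
The manifold $M$ has the homotopy type of a finite $2$-complex with Euler
characteristic zero.
By Poincar\'e duality, the image of $H^1(M;E_n)$ has half the dimension of
$H^1(\partial M;E_n)$.
By the Borel density theorem,
\begin{equation}\label{eq:H0}
H^0(M;E_n)=0,\qquad H_0(M;E_n)=0\qquad(n\ge1).
\end{equation}

\subsection{The twisted Alexander invariant}
Let $\alpha:\Delta\to\Z$ be a homomorphism which is non-zero on every
$\pi_1(T_j)$.
Such a homomorphism exists.
Indeed the kernel of $H_1(\partial M;\Q)\to H_1(M;\Q)$ is isotropic, so it
contains no $H_1(T_j;\Q)$, and we only have to avoid $k$ proper subspaces of
$H^1(M;\Q)$.

For a representation $E$ of $\Delta$, we let $\gamma$ act on $E\otimes R$,
$E\otimes\OO$ and $E\otimes\C(t)$ by $\gamma\otimes t^{\alpha(\gamma)}$.
For $t\in\C^*$ we write $E^t$ for the corresponding specialization.
If $E_n\otimes\C(t)$ is acyclic on $M$, its Reidemeister torsion
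$\T(M,E_n,\alpha)\in\C(t)^*$ is the twisted Alexander invariant.
It is defined up to a unit of $R$, and it is the alternating product of the
orders of the twisted Alexander modules \cite{KL, Kitano}.
By the universal coefficient theorem, its order at $t=1$ is
\begin{equation}\label{eq:order}
{\rm length}\,H^2(M;E_n\otimes\OO)-{\rm length}\,H^1(M;E_n\otimes\OO).
\end{equation}

\begin{lemma}\label{lem:torus}
Let $T$ be a boundary torus of $M$.
Then $H^2(T;E_n\otimes\OO)$ is isomorphic to $\OO/(t-1)^{n+1}$, and the
spaces $H^i(T;E_n)$ have dimensions $1,2,1$ for $i=0,1,2$.
If $t^\alpha$ is non-trivial on $\pi_1(T)$, then $H^*(T;E_n^t)=0$.
\end{lemma}

\begin{proof}
Let $z(\gamma)\in\C$ be the translation vector of $\gamma\in\pi_1(T)$.
We can identify $E_n$ with $\C[x,y]/(x^{n+1},y^{n+1})$ so that $\gamma$ acts
as multiplication by $\exp(z(\gamma)x+\overline{z(\gamma)}y)$.
This action is unipotent, which gives the last statement.
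The invariants and the coinvariants have dimension one, which gives the
dimensions of $H^i(T;E_n)$.

The module $H^2(T;E_n\otimes\OO)$ is the module of coinvariants, and we may
compute it over $\C[[t-1]]$.
Put $L=\log t$ and write $\alpha=cz+\bar c\bar z$ with $c\ne0$.
Then $\gamma$ acts by
$\exp\bigl(z(\gamma)(x+cL)+\overline{z(\gamma)}(y+\bar cL)\bigr)$.
Since $z$ and $\bar z$ are linearly independent, the elements $\gamma-1$
generate the ideal $(x+cL,\,y+\bar cL)$.
The quotient is $\C[[L]]/(L^{n+1})$.
\end{proof}

\subsection{Metrics on the flat bundles}
\label{sub:metric}
The trivial bundle $\HH\times V_n$ has an $\SL(2,\C)$-invariant Hermitian
metric \cite{MM, MFP}.
Its flat connection is $\nabla+\theta$, where $\nabla$ is unitary and
$\theta$ is a $\nabla$-parallel $1$-form with values in Hermitian
endomorphisms.
Up to a common sign, the values $S_a=\theta(e_a)$ on an orthonormal frame
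$e_1,e_2,e_3$ are the images of one half of a triple of Pauli matrices.
We orient $\HH$ so that, for every positive frame,
\begin{equation}\label{eq:spin}
[S_1,S_2]=iS_3\ \text{ and cyclically},\qquad
S_1^2+S_2^2+S_3^2=s(s+1),\qquad s=\frac n2 .
\end{equation}
We call a Hermitian triple satisfying \eqref{eq:spin} a
{\it triple of spin $s$}.

\subsection{Contracted Galois conjugates}
For two points of $\HH$, let $\K$ be the convex hull of the
orientation {\it reversing\/} linear isometries between their tangent spaces.

\begin{lemma}\label{lem:hull}
The set $\K$ contains every $A$ with $|A|_1\le1$.
It also contains every map whose matrix in positive orthonormal frames is
$\diag(\varepsilon,-\varepsilon,\eta)$ with $0\le\varepsilon\le1/2$ and
$0\le\eta\le1$.
\end{lemma}

\begin{proof}
For $|\varepsilon|\le1$, the matrix $\diag(\varepsilon,-\varepsilon,1)$ is a
convex combination of $\diag(1,-1,1)$ and $\diag(-1,1,1)$.
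A map of rank one and norm one has the matrix $\diag(0,0,1)$ in suitable
positive frames, so it lies in $\K$.
The first statement now follows from the singular value decomposition.
For the second, take a convex combination of
$\diag(\varepsilon,-\varepsilon,1)$ and $\diag(\varepsilon,-\varepsilon,0)$.
\end{proof}

\begin{definition}\label{def:contracted}
Let $\Gamma$ be a lattice in $G$ and $\rho$ its inclusion.
We say that $\Gamma$ has a {\it contracted conjugate\/} if there exist
$\sigma\in\Aut(\C)$, a representation $\rho':\Gamma\to G$ and a smooth map
$f:\HH\to\HH$ such that:
\begin{itemize}
\item[(1)]
$\rho^\sigma$ is conjugate to $\rho$, and $(\bar\rho)^\sigma$ is conjugate to
$\rho'$;
\item[(2)]
$f\circ\rho(\gamma)=\rho'(\gamma)\circ f$ for all $\gamma\in\Gamma$, and
$df\in\K$ at every point;
\item[(3)]
for some $0<\kappa<1$, we have $df\in\kappa\K$ on a non-empty connected
$\Gamma$-invariant open set $\widetilde\Omega\subset\HH$.
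\end{itemize}
\end{definition}

Every lattice satisfies (1) and (2) with $\sigma$ the identity and $f$ a
reflection.
The content of the definition lies in (3).

\section{The order of the zero at $t=1$ and the cuspidal cohomology}
\label{sec:main}

\subsection{Statement of the main theorem}
In this section $\Gamma$ is a non-cocompact lattice with a contracted
conjugate, and $\Delta$ is a torsion free subgroup of finite index.
We keep the notation $M$, $k$, $\alpha$ of Section \ref{sec:review}, and we
fix $n\ge1$.
First we have to know that the twisted Alexander invariant is defined.

\begin{proposition}\label{prop:acyclic}
The complex $C^*(M;E_n\otimes\C(t))$ is acyclic.
\end{proposition}

In \cite[Theorem 3.1.2]{Yamaguchi} the boundary torus produces a simple zero.
By Lemma \ref{lem:torus}, we expect each of our tori to produce a zero of
order $n+1$.
The main theorem says that nothing else contributes.

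\begin{theorem}\label{thm:main}
The restriction
\[
H^2(M;E_n\otimes\OO)\to H^2(\partial M;E_n\otimes\OO)
\]
is an isomorphism, and $\T(M,E_n,\alpha)$ has a zero of order exactly
$(n+1)k$ at $t=1$.
Moreover
\[
H^1_\cusp(\Delta;E_n)=0,\qquad\dim H^1(\Delta;E_n)=k.
\]
\end{theorem}

These statements are unchanged if we apply $\sigma$ to the coefficients of the
cochain complexes and leave $t$ fixed.
The inclusion of $\Delta$ lifts to $\SL(2,\C)$ \cite{Culler}.
By Definition \ref{def:contracted}\,(1), the automorphism $\sigma$ carries
$E_n$ to
\[
F=V_n(\rho)\otimes V_n(\rho'),
\]
for suitable lifts of $\rho$ and $\rho'$.
So it suffices to work with $F$.
The equalities \eqref{eq:H0} and Lemma \ref{lem:torus} hold for $F$ as well.

Put $\Omega=\widetilde\Omega/\Delta$.
Since $\widetilde\Omega$ is connected, $\Omega$ is a connected open subset of
$M^\circ$ and $\pi_1(\Omega)\to\pi_1(M)$ is onto.

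\subsection{An integral inequality}
We give $V_n(\rho)$ the metric of Subsection \ref{sub:metric}, and
$V_n(\rho')$ the pull-back of that metric by $f$.
For $|t|=1$, the bundle $F^t$ is the product of $F$ with a unitary flat line
bundle.
Its flat connection is
\[
D=\nabla+\theta+\theta',
\]
where $\nabla$ is unitary, $\theta$ acts on $V_n(\rho)$, and
$\theta'=f^*\theta$ acts on $V_n(\rho')$.
We write $D$ also for the exterior derivative and $D^*$ for its formal
adjoint.

\begin{lemma}\label{lem:inequality}
Let $|t|=1$, and let $\xi$ be a smooth square integrable $F^t$-valued
$1$-form on $M^\circ$.
Suppose that $D^*\xi=0$ and that $\beta=D\xi$ has compact support in $\Omega$.
Then
\[
\|\xi\|_{L^2(\Omega)}\le\frac{2}{(1-\kappa)n}\,\|\beta\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We regard $\R\oplus T^*M^\circ$ as a bundle of quaternion algebras, with
$e_a^2=-1$ and $e_1e_2=e_3$ for a positive orthonormal frame.
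The product is parallel.
For two vectors we have
\[
e\,\xi=-\langle e,\xi\rangle+e\times\xi,\qquad
\xi\,e=-\langle e,\xi\rangle-e\times\xi .
\]
On $(\R\oplus T^*M^\circ)\otimes F^t$, let $I_a$ be $-i$ times the right
multiplication by $e_a$.
The operators $I_a$ are Hermitian, commute with left multiplications,
anticommute with each other, and satisfy $I_a^2=1$ and $I_1I_2=iI_3$.
Put $S_a=\theta(e_a)$, $\theta'_a=\theta'(e_a)$ and
\[
\D_0=\sum_ae_a\nabla_{e_a},\qquad
\Lambda_1=\sum_aI_aS_a,\qquad
\Lambda=\Lambda_1+\sum_aI_a\theta'_a,\qquad
\D=\D_0-i\Lambda .
\]
The operator $\D_0$ is elliptic and formally self-adjoint, and $\Lambda$ is
Hermitian.
The two product formulas show that, on $1$-forms,
\begin{equation}\label{eq:dirac}
\D\xi=D^*\xi+*D\xi .
\end{equation}

From \eqref{eq:spin} we get $\Lambda_1^2=s(s+1)-\Lambda_1$.
Hence
\[
\Psi=\frac{2\Lambda_1+1}{2s+1}
\]
is a Hermitian involution.
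On its eigenspaces $\Psi=1$ and $\Psi=-1$, the operator $\Lambda_1$ equals $s$
and $-s-1$ respectively.
The involution $\Psi$ is parallel and commutes with left multiplications, so
it commutes with $\D_0$.
Therefore $(\D_0b,\Psi b)$ is real for every smooth compactly supported
section $b$, and
\begin{equation}\label{eq:virial}
(Bb,b)=-{\rm Im}\,(\D b,\Psi b),\qquad
\text{where }B=\tfrac12(\Psi\Lambda+\Lambda\Psi).
\end{equation}

\begin{claim}\label{claim:positive}
We have $B\ge0$ everywhere and $B\ge(1-\kappa)s$ on $\Omega$.
\end{claim}

\noindent
{\it Proof of Claim \ref{claim:positive}.\/}
Put $J_a=S_a+I_a/2$.
Since $\Lambda_1I_a+I_a\Lambda_1=2S_a$, we have
\[
(2s+1)B=2s(s+1)-\Lambda_1+2\sum_aJ_a\theta'_a .
\]
At a given point $\theta'_a=\theta(Ae_a)$ with $A=df$, so $B=B(A)$ is an
affine function of $A$.
For $A=0$ we have $B(0)=\Psi\Lambda_1\ge s$.

The $J_a$ commute with $\Psi$, and
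$\sum_aJ_a^2=s(s+1)+3/4+\Lambda_1$.
Thus they form a triple of spin $j=s\pm1/2$ on the eigenspace $\Psi=\pm1$.
Let $A$ be an orientation reversing isometry.
Then $-A$ preserves the orientation, so the $-\theta'_a$ form a triple of
spin $s$, which commutes with the $J_a$.
The largest spin in the tensor product is $j+s$, and hence
\[
-2\sum_aJ_a\theta'_a\le(j+s)(j+s+1)-j(j+1)-s(s+1)=2js .
\]
It follows that
\begin{align*}
(2s+1)B(A)&\ge s(2s+1)-2s(s+\tfrac12)=0 &&\text{on }\Psi=1,\\
(2s+1)B(A)&\ge(s+1)(2s+1)-2s(s-\tfrac12)>0 &&\text{on }\Psi=-1.
\end{align*}
By convexity $B(A)\ge0$ for all $A\in\K$.
For such $A$ we get
$B(\kappa A)=\kappa B(A)+(1-\kappa)B(0)\ge(1-\kappa)s$.
\hfill (Claim \ref{claim:positive}) $\Box$

\medskip

Since $M^\circ$ is complete, there are compactly supported functions
$0\le\chi_l\le1$ which exhaust $M^\circ$ and satisfy
$\sup|d\chi_l|\to0$.
By \eqref{eq:dirac}, we have
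$\D(\chi_l\xi)=\chi_l\,{*\beta}+d\chi_l\,\xi$.
Applying \eqref{eq:virial} and Claim \ref{claim:positive} to $b=\chi_l\xi$
gives
\[
(1-\kappa)s\,\|\chi_l\xi\|^2_{L^2(\Omega)}
\le\|\beta\|_{L^2}\|\xi\|_{L^2(\Omega)}+\sup|d\chi_l|\,\|\xi\|_{L^2}^2 .
\]
The lemma follows as $l\to\infty$.
\end{proof}

We apply this lemma in the following way.
Let $\xi_0$ be a smooth compactly supported $F^t$-valued $1$-form.
Let $Z$ be the $L^2$-closure of the forms $D\phi$, where $\phi$ is a smooth
compactly supported section.
Denote by $\xi_0^\perp$ the component of $\xi_0$ orthogonal to $Z$.
Then
\begin{equation}\label{eq:projection}
D\xi_0^\perp=D\xi_0,\qquad D^*\xi_0^\perp=0
\end{equation}
as distributions, and $\xi_0^\perp$ is smooth because $\D$ is elliptic.

\subsection{Proof of Proposition \ref{prop:acyclic}}
Call $t$ {\it generic\/} if $|t|=1$ and $t^\alpha$ is non-trivial on every
$\pi_1(T_j)$.
This excludes only finitely many points of the unit circle.

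\begin{proof}[Proof of Proposition \ref{prop:acyclic}]
It is enough to prove that, for generic $t$,
\begin{equation}\label{eq:generic}
H^*(M;F^t)=0,\qquad H^*(M,\partial M;F^t)=0 .
\end{equation}
By Lemma \ref{lem:torus} the boundary is acyclic.
So these two groups are isomorphic, and they vanish in degree zero.

A class in $H^1(M;F^t)$ is then represented by a closed compactly supported
form $\xi_0$.
By \eqref{eq:projection} and Lemma \ref{lem:inequality}, the form
$\xi_0^\perp$ vanishes on $\Omega$.
Thus $\xi_0|_\Omega$ is an $L^2$-limit of exact forms.
It pairs to zero with every closed compactly supported $2$-form on $\Omega$
with values in the dual bundle.
By Poincar\'e duality, $\xi_0$ is exact on $\Omega$.
The restriction $H^1(M;F^t)\to H^1(\Omega;F^t)$ is injective because
$\pi_1(\Omega)\to\pi_1(M)$ is onto.
Hence $H^1(M;F^t)=0$.
Since the Euler characteristic is zero, $H^2(M;F^t)=0$ too.
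\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We begin with an algebraic lemma, which lets us pass to the limit $t\to1$.

\begin{lemma}\label{lem:limit}
Let $d$ be a matrix and $y$ a vector over $\OO$.
Suppose that $d(t_l)x_l=y(t_l)$ for a sequence $t_l\to1$ with $t_l\ne1$ and a
bounded sequence of complex vectors $x_l$.
Then $y=dx$ for some vector $x$ over $\OO$.
\end{lemma}

\begin{proof}
Invertible matrices over $\OO$ and their inverses are bounded near $t=1$.
So we may assume that $d$ is in Smith normal form.
If a row of $d$ is zero, the corresponding entry of $y$ vanishes at every
$t_l$ and is zero.
If a row has the entry $(t-1)^m$, the corresponding entry of $y$ is
$O(|t_l-1|^m)$ at $t_l$ and is divisible by $(t-1)^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The main step is the following.

\begin{claim}\label{claim:zero}
The map $H^2(M,\partial M;F\otimes R)\to H^2(M;F\otimes\OO)$ is zero.
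\end{claim}

\noindent
{\it Proof of Claim \ref{claim:zero}.\/}
Let $M_\alpha\to M^\circ$ be the $\Z$-covering defined by $\alpha$, and let
$\Omega_\alpha$ be the preimage of $\Omega$.
The source of the map is the compactly supported cohomology
$H^2_c(M_\alpha;F)$.
The map $H^2_c(\Omega_\alpha;F)\to H^2_c(M_\alpha;F)$ is Poincar\'e dual to
$H_1(\Omega;F\otimes R)\to H_1(M;F\otimes R)$, which is onto.
So a given class is represented by a closed $2$-form $\beta$ with compact
support in $\Omega_\alpha$.
Summing the deck translates of $\beta$ with the weights $t^j$, we obtain closed
$F^t$-valued forms $\beta_t$ on $M^\circ$.
They are supported in a fixed compact subset of $\Omega$.
They and their derivatives are bounded uniformly for $|t|=1$.

Let $t$ be generic.
By \eqref{eq:generic} we have $\beta_t=D\xi_0$ for a compactly supported form
$\xi_0$.
Put $\xi_t=\xi_0^\perp$.
Then $D\xi_t=\beta_t$ and $D^*\xi_t=0$, and
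Lemma \ref{lem:inequality} bounds $\|\xi_t\|_{L^2(\Omega)}$ independently of
$t$.
In a local flat unitary trivialization of the line bundle, the operator $\D$
does not depend on $t$.
Interior elliptic estimates for $\D\xi_t=*\beta_t$ therefore bound $\xi_t$
pointwise on each compact subset of $\Omega$, independently of $t$.

Choose a finite simplicial $2$-complex $W$ and a homotopy equivalence
$W\to M^\circ$ which is smooth on each simplex.
Since the pair $(M^\circ,\Omega)$ is $1$-connected, we may assume that the
$1$-skeleton is mapped into $\Omega$.
Integrating $\beta$ over the lifts of the $2$-simplices gives a cochain
$y\in C^2(W;F\otimes R)$, which represents the image of our class.
Integrating $\xi_t$ over the edges gives cochains $x_t\in C^1(W;F^t)$, which
are bounded independently of $t$.
If $d$ is the coboundary operator of $W$, then $d(t)x_t=y(t)$ by Stokes'
theorem.
By Lemma \ref{lem:limit}, $y$ is a coboundary over $\OO$.
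\hfill (Claim \ref{claim:zero}) $\Box$

\medskip

Consider the exact sequence of the pair with coefficients in $F\otimes\OO$:
\[
H^2(M,\partial M)\to H^2(M)\to H^2(\partial M)\to H^3(M,\partial M).
\]
The first map is zero by Claim \ref{claim:zero} and localization.
The last module is isomorphic to $H_0(M;F\otimes\OO)$, which vanishes by
\eqref{eq:H0} and Nakayama's lemma.
Thus the middle map is an isomorphism.
By Lemma \ref{lem:torus},
\begin{equation}\label{eq:module}
H^2(M;F\otimes\OO)\cong\bigl(\OO/(t-1)^{n+1}\bigr)^k .
\end{equation}

As in \cite[Section 3.2]{Yamaguchi}, we now use the long exact sequence of
\[
0\to F\otimes\OO\xrightarrow{\,t-1\,}F\otimes\OO\to F\to0 .
\]
Since $H^0(M;F)=0$, multiplication by $t-1$ is injective on
$H^1(M;F\otimes\OO)$.
This module is torsion by Proposition \ref{prop:acyclic}, so it is zero.
By \eqref{eq:order} and \eqref{eq:module}, the order of the zero is $(n+1)k$.

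The same sequence shows that $H^2(M;F)$ is the cokernel of $t-1$ on
\eqref{eq:module}, so it has dimension $k$.
Since the Euler characteristic is zero, $\dim H^1(M;F)=k$.
Returning to $E_n$, the image of $H^1(M;E_n)$ in $H^1(\partial M;E_n)$ also
has dimension $k$, by Subsection \ref{sub:cusp} and Lemma \ref{lem:torus}.
Hence the restriction is injective.
\end{proof}

\section{Applications.}
\label{sec:applications}

We now construct lattices with a contracted conjugate.
They are Dehn fillings of an orbifold with two cusps, one of which is rigid.

\subsection{Dehn fillings of a pyramid orbifold}
In the upper half space, consider the region above the unit hemisphere
centered at $0$ and over the rectangle $0\le x\le\sqrt3/2$, $0\le y\le1/2$.
Let $r_0$ be the reflection in the hemisphere, and let $r_1,r_2,r_3,r_4$ be
the reflections in the planes $x=\sqrt3/2$, $y=1/2$, $x=0$, $y=0$.
These planes meet the hemisphere at the angles $\pi/6,\pi/3,\pi/2,\pi/2$.
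So the region is a Coxeter pyramid of finite volume, with the ideal vertices
$\infty$ and $e^{\pi i/6}$.

Let $\Pi$ be the orientation preserving subgroup of its reflection group.
It is generated by the elements $a_j=r_0r_j$, of orders $6,3,2,2$.
Put
\[
\mu=r_3r_1,\qquad\lambda=r_4r_2,\qquad\nu=r_3r_4,
\]
so that $a_1=a_3\mu$, $a_4=a_3\nu$ and $a_2=a_4\lambda$.
The stabilizer of $\infty$ is $\Pi_\infty=\langle\mu,\lambda,\nu\rangle$.
Here $\mu,\lambda$ are translations and $\nu$ is an involution which inverts
them.
The stabilizer of $e^{\pi i/6}$ is the Euclidean $(2,3,6)$ triangle group
$\Pi_c=\langle a_1,a_2\rangle$.

Remove from $\HH$ a $\Pi$-invariant family of open horoballs with disjoint
closures, one at each parabolic fixed point.
Denote the remainder by $\widetilde Q$, and put $Q=\widetilde Q/\Pi$.
We fill the cusp $\infty$ along the slope $\mu\lambda$ with cone angle
$2\pi/N$.
Thurston's hyperbolic Dehn filling theorem for orbifolds
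(see \cite{DM} and \cite[Appendix B]{BP}) gives the following for all large
$N$.
\begin{itemize}
\item[(F1)]
There are homomorphisms $\rho_N:\Pi\to G$ which converge to the inclusion.
The image $\Gamma_N$ is a lattice with one cusp, whose stabilizer is
$\rho_N(\Pi_c)\cong\Pi_c$.
\item[(F2)]
$\rho_N(\mu)$ and $\rho_N(\lambda)$ are loxodromic with a common axis.
Their complex lengths tend to $0$ and add up to $2\pi i/N$.
\item[(F3)]
$Q$ embeds in $\HH/\Gamma_N$, inducing $\rho_N$, and the induced metrics on $Q$
converge smoothly to the original one.
The complement consists of a neighborhood of the cusp and a neighborhood of
the image of the axis, with groups $\rho_N(\Pi_c)$ and $\rho_N(\Pi_\infty)$.
The distance from $Q$ to the image of the axis tends to infinity.
\end{itemize}

We identify $\SL(2,\C)$ with the complex quaternions of norm one, using the
basis $1,\qi,\qj,\qk$.
We write $[q]$ for the class of $q$ in $G$.
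Under this identification, applying $\sigma\in\Aut(\C)$ to the four
coordinates agrees, up to conjugation, with applying it to the matrix entries.
The real unit quaternions fix a point $o\in\HH$, which lies on the axis $\ell$
of the elements $e^{u\qk}=\cos u+\qk\sin u$.
With a suitable orientation of $\ell$, the element $e^{u\qk}$ has complex
length $2iu$.

\begin{lemma}\label{lem:normal}
Let $\varphi:\Pi\to G$ preserve the orders of $a_1,\ldots,a_4$, and suppose that
\[
\varphi(\mu)=[e^{u\qk}],\qquad\varphi(\lambda)=[e^{v\qk}],\qquad
\varphi(\nu)=[\qi].
\]
Then $\sin u\sin v\ne0$ and $3\cot^2u+\cot^2v=0$.
After conjugation by $1$ or $\qk$, we have
\begin{equation}\label{eq:normal}
\varphi(a_3)=[q^{-1}],\qquad
q=\frac{\sqrt3}{2\sin u}\,\qk+\frac1{2\sin v}\,\qi\qk .
\end{equation}
In particular $(\cot u,\cot v)$ determines $\varphi$ up to conjugation.
\end{lemma}

\begin{proof}
Write $\varphi(a_3)=[q^{-1}]$.
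The images of $a_1,a_2,a_3,a_4$ are the classes of $q^{-1}p$ for
$p=e^{u\qk},\ \qi e^{v\qk},\ 1,\ \qi$.
The trace of $q^{-1}p$ is twice the bilinear scalar product of $q$ and $p$.
The orders force these traces to be $\pm\sqrt3,\pm1,0,0$.
Hence $q=c_1\qk+c_2\qi\qk$ with $c_1\sin u=\pm\sqrt3/2$ and $c_2\sin v=\pm1/2$.
The equation $c_1^2+c_2^2=1$ is $3\cot^2u+\cot^2v=0$.
We can change both signs by replacing $q$ with $-q$.
We can change the sign of $c_2$ alone by conjugating with $\qk$, which does not
alter $\varphi|_{\Pi_\infty}$.
Finally, $\cot u$ and $\cot v$ determine $[e^{u\qk}]$ and $[e^{v\qk}]$.
\end{proof}

By (F1) and (F2), a conjugate of $\rho_N$ has this normal form with
\[
u,v\to0,\qquad u+v=\pi/N .
\]
From now on $\rho_N$ denotes this conjugate.
Put $X=\cot u$, $Y=\cot v$ and $C=\cot(\pi/N)$.
By Lemma \ref{lem:normal} we have $Y=\tau X$, where $\tau=\omega-\omega^2$ for a
primitive cube root of unity $\omega$.
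The addition formula $XY-1=C(X+Y)$ becomes
\begin{equation}\label{eq:quadratic}
\tau X^2-(1+\tau)CX-1=0 .
\end{equation}
The other root of this equation is $-1/Y$.
Since $(1+\tau)^2=4\omega$, its discriminant is $4\mathfrak d$, where
$\mathfrak d=\omega C^2+\tau$.

\subsection{A Galois conjugate of the holonomy}

\begin{lemma}\label{lem:galois}
Let $N=4\cdot7^m$ be large.
Then there is $\sigma\in\Aut(\C)$ which fixes $\omega$, $X$ and $Y$ and satisfies
\[
\sigma(\bar X)=-1/\bar Y,\qquad\sigma(\bar Y)=-1/\bar X .
\]
\end{lemma}

\begin{proof}
Let $\zeta=e^{2\pi i/N}$ and $K=\Q(\omega,\zeta)$.
This field contains $i$, $\tau$ and $C$.
We have $\zeta=\pm i\zeta'$ for a primitive $7^m$-th root of unity $\zeta'$.
So $w=\zeta+\zeta^{-1}=\pm i(\zeta'-\zeta'^{-1})$ has valuation one at every
prime of $K$ over $7$.
The same is true of $C^2-1=2w/(2-w)$.
Now write
\[
\mathfrak d=(\omega+\tau)+\omega(C^2-1),\qquad
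\bar{\mathfrak d}=(\omega^2-\tau)+\omega^2(C^2-1).
\]
The product $(\omega+\tau)(\omega^2-\tau)$ equals $7$, and its two factors are
coprime in $\Z[\omega]$.
Choose a prime $\mathfrak p$ of $K$ dividing $\omega^2-\tau$.
This factor has valuation $6\cdot7^{m-1}>1$ at $\mathfrak p$.
Therefore $\bar{\mathfrak d}$ has valuation one at $\mathfrak p$, while
$\mathfrak d$ is a unit there.

It follows that $K(X)=K(\sqrt{\mathfrak d})$ is unramified at $\mathfrak p$, and
that $\bar{\mathfrak d}$ is not a square in $K(X)$.
So the complex conjugate of \eqref{eq:quadratic} is irreducible over $K(X)$.
Let $\sigma$ be an automorphism of $\C$ which fixes $K(X)$ and exchanges the two
roots $\bar X$ and $-1/\bar Y$.
Then $\sigma(\bar Y)=-\bar\tau/\bar Y=-1/\bar X$.
\end{proof}

By Lemma \ref{lem:normal}, $\rho_N^\sigma$ is conjugate to $\rho_N$.
Likewise $(\bar\rho_N)^\sigma$ is conjugate to the representation $\rho'_N$ in
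the normal form \eqref{eq:normal} with the parameters
\[
u'=\bar v+\frac\pi2,\qquad v'=\bar u+\frac\pi2 .
\]
In particular $\rho'_N$ factors through $\Gamma_N$.
It has the following three properties.
\begin{itemize}
\item[(a)]
As $N\to\infty$, the representations $\rho'_N$ converge to a representation
which fixes $o$.
Indeed $u',v'\to\pi/2$, so all the quaternions in the normal form become real.
\item[(b)]
The actions of $\Pi_\infty$ on the line $\ell$ through $\rho_N$ and through
$\rho'_N$ are equal.
Indeed $u+v$ is real, so ${\rm Im}\,u'={\rm Im}\,u$ and
${\rm Im}\,v'={\rm Im}\,v$, and both representations send $\nu$ to $[\qi]$.
\item[(c)]
The restrictions of $\rho'_N$ and $\bar\rho_N$ to $\Pi_c$ are conjugate in $G$.
Indeed $\rho_N(\Pi_c)$ is conjugate to the group of maps
$z\mapsto\pm\omega^jz+b$ with $b\in\Z[\omega]$, and $\sigma$ fixes $\omega$.
\end{itemize}

\subsection{Construction of the equivariant map}

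\begin{proposition}\label{prop:example}
If $N=4\cdot7^m$ is sufficiently large, then $\Gamma_N$ has a contracted
conjugate.
\end{proposition}

\begin{proof}
We have verified Definition \ref{def:contracted}\,(1).
We define an equivariant map separately over $Q$ and over the two ends, and then
glue.
Fix disjoint collars of the two boundary components of $Q$.
Let $U_\infty$ and $U_c$ be their lifts to $\widetilde Q$ which are stabilized by
$\Pi_\infty$ and $\Pi_c$.
By (F3) we regard maps on $\HH$ as maps on $\widetilde Q$ through the developing
map of $\HH/\Gamma_N$.
We form convex combinations of points of $\HH$ in the hyperboloid model and
rescale them to the hyperboloid.
This operation is smooth and commutes with isometries.

\smallskip
\noindent
{\it Over $Q$.\/}
Choose a smooth compactly supported function $\psi\ge0$ on $\widetilde Q$ with
$\sum_{g\in\Pi}\psi(g^{-1}x)=1$.
Let $f_Q(x)$ be the convex combination of the points $\rho'_N(g)o$ with the
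weights $\psi(g^{-1}x)$.
This map is equivariant.
By (a), it converges to the constant map $o$ in the $C^1$ topology on compact
sets.

\smallskip
\noindent
{\it Over the filled end.\/}
Let $f_\infty:\HH\to\ell$ be the nearest point projection.
It is $\Pi_\infty$-equivariant by (b).
At distance $r$ from $\ell$, its differential has rank one and norm $1/\cosh r$.
So $df_\infty\in\K$ everywhere by Lemma \ref{lem:hull}, and
$df_\infty\to0$ uniformly on $U_\infty$ by (F3).
The collar $U_\infty$ contains a fixed point of $\nu$.
Its image is the fixed point of $[\qi]$ on $\ell$, which is $o$.
Hence $f_\infty$ converges to $o$ in the $C^1$ topology on compact subsets of
$U_\infty$.

\smallskip
\noindent
{\it Over the cusp.\/}
Take upper half space coordinates $(z,h)$ on the source, in which
$\rho_N(\Pi_c)$ is the group in (c) and $a_1$ fixes $z=0$.
By (c), there are equally oriented coordinates on the target in which
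$\rho'_N|_{\Pi_c}$ is the complex conjugate action.
Let $(z_N,H_N)$ be the coordinates of $o$ in the target.
By (a), the translation $z\mapsto z+1$ and the rotation $\rho'_N(a_1)$ move $o$
by distances tending to zero.
Hence $H_N\to\infty$, and the distance from $o$ to $(0,H_N)$ tends to zero.

By (F3) there is a constant $h_1$, independent of $N$, such that $h\le h_1$ on
$U_c$.
Fix a smooth function $\phi(h)$ such that $\phi=1$ for $h\le h_1$,
$0\le h\phi'/\phi\le1$ everywhere, and $\phi(h)/h$ is constant for large $h$.
Put
\[
f_c(z,h)=(\bar z,\,H_N\,\phi(h)).
\]
This map is $\Pi_c$-equivariant.
In the coordinate frames, rescaled to be orthonormal, its differential is
\[
\diag(\varepsilon,-\varepsilon,\eta),\qquad
\varepsilon=\frac h{H_N\phi(h)},\qquad\eta=\frac{h\phi'(h)}{\phi(h)} .
\]
Since $\varepsilon\to0$ uniformly, Lemma \ref{lem:hull} shows that $df_c\in\K$
everywhere for large $N$.
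On $U_c$ we have $\eta=0$, so $df_c\to0$ there.
The fixed points of $a_1$ in $U_c$ are sent to $(0,H_N)$.
Hence $f_c$ converges to $o$ in the $C^1$ topology on compact subsets of $U_c$.

\smallskip
\noindent
{\it Gluing.\/}
Extend $f_\infty$ and $f_c$ equivariantly to all lifts of the respective ends and
collars.
On each collar, pass from $f_Q$ to $f_\infty$ or $f_c$ by a convex combination,
using a cutoff function on $Q$ which does not depend on $N$.
Since $\rho'_N$ factors through $\Gamma_N$, we obtain a smooth map
$f:\HH\to\HH$ which is equivariant with respect to $\rho_N$ and $\rho'_N$.

On a compact fundamental set in $\widetilde Q$, all the maps being combined
converge to the same constant in the $C^1$ topology.
So for large $N$ we have $|df|_1\le1/2$ over $Q$, and hence $df\in\frac12\K$
there.
Over the two ends $df\in\K$, as shown above.
Finally, the preimage in $\HH$ of the interior of $Q$ is connected, because
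$\Pi\to\Gamma_N$ is onto.
We take it as $\widetilde\Omega$, with $\kappa=1/2$.
\end{proof}

\subsection{On the questions of Finis, Grunewald and Tirao}

\begin{theorem}\label{thm:application}
For all sufficiently large $m$, the one-cusped lattice $\Gamma=\Gamma_N$ with
$N=4\cdot7^m$ has the following properties.
\begin{enumerate}
\item
$H^1_\cusp(\Gamma;E_n)=0$ for all $n\ge0$.
\item
$H^1_\cusp(\Delta;E_n)=0$ for every finite index subgroup $\Delta$ of $\Gamma$
and all $n\ge1$.
\item
For every such $\Delta$, the dimension of $H^1(\Delta;E_n)$ is bounded as
$n\to\infty$.
If $\Delta$ is torsion free, it equals the number of cusps for all $n\ge1$.
\end{enumerate}
These lattices lie in infinitely many commensurability classes.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:example}, Theorem \ref{thm:main} applies to every
torsion free subgroup of finite index and every $n\ge1$.
Any $\Delta$ contains such a subgroup, and restriction to it is injective and
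preserves cuspidal classes.
This proves (2) and (3).
The group $\Gamma$ is generated by elements of finite order, so
$H^1(\Gamma;\C)=0$.
Together with (2), this proves (1).

The square of $\rho_N(\mu\lambda)$ has trace $\pm2\cos(2\pi/N)$.
So the degree of the invariant trace field of $\Gamma_N$ tends to infinity.
This field is an invariant of the commensurability class \cite{MR}.
\end{proof}

\begin{remark}
The preimages of the $\Gamma_N$ in $\SL(2,\C)$ have the same cohomology in $E_n$.
Thus (1) gives non-cocompact lattices as asked for in \cite[Problem C]{FGT}.
Statements (2) and (3) give negative answers, among non-cocompact lattices, to
the two questions on finite index subgroups in \cite[Section 1.2]{FGT}.
The case $n=2$ of (2), together with \cite{MFP}, says that every finite manifold
cover of $\HH/\Gamma_N$ is infinitesimally projectively rigid relative to the
cusps in the sense of \cite{HP}.
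\end{remark}

\begin{remark}
The lower bound for $m$ is independent of $n$ and $\Delta$, but we have not made
it explicit.
We also do not decide whether the particular one-cusped groups computed in
\cite{FGT} have property (1).
\end{remark}

\end{document}
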